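\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\coeff}{\operatorname{coeff}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\gm}{\mathbb{G}_m}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

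\numberwithin{equation}{section}

\begin{document}

\title[The Jordan property in degree two]{The Jordan property for Brauer groups and second homotopy groups of Fano type varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we extend the Jordan property of Fano type varieties from the fundamental group to the second homotopy group and the Brauer group.
Let $X$ be a Fano type variety, or a klt quasi-cone, of dimension $n$.
We prove that the torsion of $\pi_2(X_{\reg})$ is the direct sum of a group with at most $2n^2$ generators and a group whose exponent is bounded in terms of $n$.
No bound on the singularities is assumed.
This controls the second homotopy group of the simply connected factorial canonical cover of a Fano type variety, which neither finite covers nor Cox rings can alter.
The result follows from a theorem on Brauer groups of log Calabi--Yau pairs of Fano type.
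Finally, we show that both summands are needed, that the number of generators in the theorem on Brauer groups must grow quadratically, and that the analogous statement for $\pi_3$ is false.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two theorems govern the fundamental group of the smooth locus of a Fano type variety or of a klt singularity.
Braun proved that this group is finite~\cite{Bra21}.
Braun, Filipazzi, Moraga, and Svaldi proved that it has the \emph{Jordan property}: in dimension $n$, it contains a normal abelian subgroup of rank at most $n$ whose index is bounded in terms of $n$~\cite{BFMS22}.
Thus, although these varieties do not form a bounded family, their fundamental groups can only grow in a very restricted way.

In~\cite{BM24}, Braun and Moraga use these theorems to bound the iteration of Cox rings and to construct the \emph{simply connected factorial canonical cover} (or \emph{scfc cover}).
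Topologically, the construction has two steps.
A finite cover removes $\pi_1$, and a torus bundle removes the free part of $\pi_2$.
The torsion of $\pi_2$, which is dual to a Brauer group, survives.
A principal bundle under a connected group $G$ replaces $\pi_2$ with the kernel of a homomorphism $\pi_2\to\pi_1(G)$.
Hence, this torsion is the first invariant on which semi-simple groups can act and tori cannot.
Semi-simple covers are proposed in~\cite{BM24} as the next object of study.
This leads to the question of this article: is there a Jordan property in degree two?

The evidence comes from low dimensions.
Koll\'ar proved that the torsion in the second homology of a simply connected positive Sasakian $5$-manifold is one of the groups
\[
(\zz/m)^2,\quad (\zz/5)^4,\quad (\zz/4)^4,\quad (\zz/3)^4,\quad (\zz/3)^6,\quad (\zz/3)^8,\quad (\zz/2)^{2g},
\]
see~\cite[Theorem 1.4]{Kol05}.
These manifolds are links of isolated klt quasi-cones of dimension three.
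Brauer classes on del Pezzo surfaces with singularities or ramification are studied in~\cite{CK03,Bri13}.
In higher dimensions, even a Fano manifold can have a non-trivial Brauer group~\cite{OR24}.
For $\epsilon$-lc Fano varieties, finitely many groups occur by Birkar's boundedness theorem~\cite{Bir21}.
Our first result holds in every dimension and makes no assumption on the log discrepancies.

\begin{introthm}\label{intro:brauer}
For every $n$, there is a positive integer $c(n)$ with the following property.
If $X$ is an $n$-dimensional variety of Fano type, then
\[
\Br(X_{\reg})\cong A\oplus E,
\]
where $A$ and $E$ are finite, $A$ is generated by at most $2n^2$ elements, and $c(n)E=0$.
\end{introthm}

The summands $A$ and $E$ play the roles of the abelian subgroup and of the bounded quotient in the classical Jordan property.
The topological counterpart of Theorem~\ref{intro:brauer} also covers klt quasi-cones, whose singularities need not be isolated.

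\begin{introthm}\label{intro:pi2}
Let $X$ be a variety of Fano type, or a klt quasi-cone, of dimension $n$.
The torsion subgroups of $\pi_2(X_{\reg})$ and of $H_2(X_{\reg},\zz)$ both have the form $A\oplus E$, where $A$ is generated by at most $2n^2$ elements and $c(n)E=0$.
\end{introthm}

The scfc cover of an $n$-dimensional variety can have arbitrarily large dimension.
Nevertheless, its second homotopy group is controlled by $n$ alone.

\begin{introthm}\label{intro:scfc}
Let $Y$ be the scfc cover of an $n$-dimensional variety of Fano type.
Then, $\pi_2(Y_{\reg})$ is a finite group, and $c(n)\pi_2(Y_{\reg})$ is generated by at most $2n^2$ elements.
\end{introthm}

The proofs go by induction on the dimension, and this forces us to allow ramified classes.
Let $(X,B)$ be a log canonical pair.
For a prime divisor $P\subset X$, let $m_P\in\zz_{\geq 1}\cup\{\infty\}$ be the largest value with $1-1/m_P\leq\coeff_P(B)$.
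Writing $\partial_P$ for the residue along $P$, we define the \emph{orbifold Brauer group}
\[
\Br(X,B):=\{\alpha\in\Br(\cc(X))\mid m_P\,\partial_P(\alpha)=0\text{ for every $P$ with }m_P<\infty\}.
\]
It contains $\Br(X_{\reg}\setminus\lfloor B\rfloor)$, and it may be infinite.
The following is the main theorem of the article.

\begin{introthm}\label{intro:cy}
Let $X$ be an $n$-dimensional variety of Fano type.
Let $(X,B)$ be a log canonical pair with $K_X+B\sim_\qq 0$.
Then, there is a homomorphism
\[
\Br(X,B)\to(\qq/\zz)^{2n^2}
\]
whose kernel is annihilated by $c(n)$.
\end{introthm}

As in the proofs of the Jordan property in~\cite{PS16,BFMS22}, we pass to a Mori fiber space with bounded general fiber.
However, a Brauer class does not provide a finite cover on which to run an equivariant minimal model program.
We use a bounded complement instead to decide which divisors may carry ramification.
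We then follow the residues of the class along the horizontal part of the complement, using the reciprocity law that goes back to~\cite{AM72}.
Once these residues vanish, a bounded multiple of the class comes from the function field of the base.
The difficulty is that it may ramify there, because a residue can disappear on a fiber with many conjugate components.
The next theorem overcomes this.

\begin{introthm}\label{intro:fibers}
For all positive integers $d$ and $N$, there is a constant $c(d,N)$ with the following property.
Let $(Y,B)$ be a projective log canonical pair with $N(K_Y+B)\sim 0$.
Let $f\colon Y\to S$ be a contraction whose general fiber is a $\frac1N$-lc Fano variety of dimension $d$.
Let $D\subset S$ be a prime divisor which is not the image of a log canonical center.
Then, for every prime divisor $P\subset Y$ with $f(P)=D$, the algebraic closure of $\cc(D)$ in $\cc(P)$ has degree at most $c(d,N)$ over $\cc(D)$.
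\end{introthm}

The fibers over $D$ need not form a bounded family.
The proof shows that $P$ is a monomial valuation in one of finitely many coordinate systems.
This point of view is borrowed from the weight functions of Musta\c{t}\u{a} and Nicaise~\cite{MN15}.

The shape of our statements cannot be improved, as standard examples show (see Subsection~\ref{subsec:examples}).
In dimension three, the exponent of $A$ and the number of generators of $E$ are both unbounded.
In Theorem~\ref{intro:cy}, the number $2n^2$ cannot be replaced by anything smaller than $\binom n2$.
In dimension four, there are klt quasi-cones with $2$-connected link and $\pi_3\cong(\zz/m)^g$, where $m$ and $g$ are both arbitrarily large.
Hence, the Jordan property stops at $\pi_2$.

Some questions remain open.
Our argument is global, and we do not prove Theorem~\ref{intro:pi2} for klt singularities that are not quasi-cones.
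The constant $c(n)$ is not explicit, and we do not expect $2n^2$ to be the optimal number of generators.

\subsection*{Structure of the paper}
Section~\ref{sec:prel} collects what we need about residues, complements, and bounded families.
In Section~\ref{sec:fib}, we construct the fibration used in the induction and prove Theorem~\ref{intro:fibers}.
In Section~\ref{sec:bound}, we bound unramified classes, first in degree one and then in degree two.
Section~\ref{sec:ex} contains the examples and the proofs of Theorems~\ref{intro:brauer}--\ref{intro:cy}.

\section{Preliminaries}\label{sec:prel}

Unless another field is named, varieties are defined over $\cc$.
Boundaries have rational coefficients.
For the minimal model program, we follow~\cite{KM98,Kol13}.
In Subsections~\ref{subsec:type} and~\ref{subsec:res}, we set up the algebraic language.
In Subsection~\ref{subsec:compl}, we recall Birkar's theorems, and in Subsection~\ref{subsec:top}, we draw some topological consequences.

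\subsection{Abelian groups of bounded type}\label{subsec:type}
In this subsection, we name the property that is carried through the induction.

\begin{definition}
An abelian group $A$ is \emph{of type $(c,r)$} if there is a homomorphism $A\to(\qq/\zz)^r$ whose kernel is annihilated by the positive integer $c$.
\end{definition}

\begin{lemma}\label{lem:type}
The following statements hold:
\begin{enumerate}
\item Subgroups and quotients of a group of type $(c,r)$ are of type $(c,r)$.
\item If $0\to A'\to A\to A''$ is exact, with $A'$ of type $(c',r')$ and $A''$ of type $(c'',r'')$, then $A$ is of type $(c'c'',r'+r'')$.
\item If $eA$ is of type $(c,r)$, then $A$ is of type $(ec,r)$.
\item A finite group of type $(c,r)$ is the direct sum of a group with at most $r$ generators and a group annihilated by $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) holds because every quotient of $(\qq/\zz)^r$ embeds in $(\qq/\zz)^r$.
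For (2), extend the given homomorphism on $A'$ to $A$, using that $\qq/\zz$ is injective, and combine it with the one pulled back from $A''$.
For (3), compose with multiplication by $e$.
In (4), $c$ times the group is generated by $r$ elements, so all but $r$ of its invariant factors divide $c$.
\end{proof}

\subsection{Residues and unramified classes}\label{subsec:res}
In this subsection, we recall some Galois cohomology. A general reference is~\cite{CTS21}.

We identify $\qq/\zz$ with the group of roots of unity.
For a field $L\supset\cc$, we write $H^q(L):=H^q(L,\qq/\zz)$, so that $H^2(L)=\Br(L)$.
A prime divisor $P$ on a normal variety $X$ defines a residue map $\partial_P\colon H^q(\cc(X))\to H^{q-1}(\cc(P))$.
Let $f\colon X\to S$ be a dominant morphism of normal varieties.
If $P$ dominates a prime divisor $D\subset S$ and has multiplicity $e$ in $f^*D$, then
\begin{equation}\label{eq:res}
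\partial_P(f^*\beta)=e\cdot\partial_D(\beta)|_{\cc(P)}.
\end{equation}
On every variety $X$, singular or not, the residues form a complex
\begin{equation}\label{eq:kato}
H^2(\cc(X))\longrightarrow\bigoplus_{\operatorname{codim}P=1}H^1(\cc(P))\longrightarrow\bigoplus_{\operatorname{codim}Z=2}\qq/\zz,
\end{equation}
where the second map is computed on the normalizations of the divisors $P$, see~\cite[Proposition 1.7]{Kat86}.

\begin{definition}
Let $(X,B)$ be a log canonical pair.
We denote by $H^q_{\nr}(X,B)$ the group of classes in $H^q(\cc(X))$ whose residue vanishes along every prime divisor of $X$ that is not a component of $\lfloor B\rfloor$.
\end{definition}

Set $U:=X_{\reg}\setminus\lfloor B\rfloor$.
By purity, we have
\[
H^1_{\nr}(X,B)=\Hom(\pi_1(U),\qq/\zz)\quad\text{and}\quad H^2_{\nr}(X,B)=\Br(U).
\]
For every smooth variety $U$, the Kummer sequence gives an exact sequence
\begin{equation}\label{eq:kummer}
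0\to\bigl(H^2(U,\zz)/c_1(\Pic U)\bigr)\otimes\qq/\zz\to\Br(U)\to H^3(U,\zz)_{\tor}\to 0.
\end{equation}
The last group is isomorphic to $H_2(U,\zz)_{\tor}$.

\subsection{Complements and bounded families}\label{subsec:compl}
In this subsection, we state the boundedness results in the form in which we use them.

A projective variety $X$ is \emph{of Fano type} if there is a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample.
On a $\qq$-factorial variety of Fano type, we can run a minimal model program for any divisor~\cite{BCHM10}.
A \emph{klt quasi-cone} is the spectrum $X$ of a finitely generated normal domain $R=\bigoplus_{k\geq0}R_k$, with $R_0=\cc$, such that $(X,\Delta)$ is klt for some $\gm$-invariant boundary $\Delta$.
A \emph{Calabi--Yau pair} is a projective log canonical pair $(X,B)$ with $K_X+B\sim_\qq0$.
The \emph{standard coefficients} are $1$ and the numbers $1-1/m$ with $m\in\zz_{\geq1}$.
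The \emph{standard approximation} of a boundary is the largest divisor below it with standard coefficients.

\begin{lemma}\label{lem:compl}
For every $n$, there is a positive integer $N$ with the following property.
Let $S$ be a $\qq$-factorial variety of Fano type of dimension at most $n$.
Let $(S,B_S+M_S)$ be a generalized log canonical pair with $K_S+B_S+M_S\sim_\qq0$, and let $\Delta$ be the standard approximation of $B_S$.
Then, there is $\Gamma\geq\Delta$ such that $(S,\Gamma)$ is log canonical and $N(K_S+\Gamma)\sim0$.
\end{lemma}

\begin{proof}
The divisor $-(K_S+\Delta)$ is pseudo-effective, so its minimal model program $S\dashrightarrow S'$ ends with $-(K_{S'}+\Delta')$ nef.
The program is crepant for the generalized pair and $S'$ is $\qq$-factorial.
Hence, $(S',\Delta')$ is log canonical.
Since $S'$ is of Fano type, \cite[Theorem 1.7]{Bir19} provides $\Gamma'\geq\Delta'$ with $(S',\Gamma')$ log canonical and $N(K_{S'}+\Gamma')\sim0$, where $N$ depends only on $n$.
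Let $(S,\Gamma)$ be the crepant transform of $(S',\Gamma')$.
On a common resolution, the pull-back of $K_{S'}+\Delta'$ is at least the pull-back of $K_S+\Delta$.
Thus, $\Gamma\geq\Delta$.
\end{proof}

\begin{definition}
Fix $n$, and let $N$ be as in Lemma~\ref{lem:compl}.
An \emph{$N$-pair} is a log canonical pair $(X,B)$ such that $X$ is of Fano type, $\dim X\leq n$, and $N(K_X+B)\sim0$.
A \emph{crepant cover} of $(X,B)$ is a finite surjective morphism $\rho\colon X'\to X$ from a normal variety such that the divisor $B'$ defined by $K_{X'}+B'=\rho^*(K_X+B)$ is effective.
\end{definition}

If a prime divisor of $X'$ has ramification index $e$ over a prime divisor with coefficient $b$, then its coefficient in $B'$ is $1-e(1-b)$.
The pair $(X',B')$ is Calabi--Yau, but $X'$ need not be of Fano type.

By~\cite[Theorem 1.1]{Bir21}, the $\frac1N$-lc Fano varieties $F$ of dimension $d$ form a bounded family.
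Thus, a fixed multiple of $-K_F$ is very ample and has bounded degree.
If $B_F\geq0$ and $N(K_F+B_F)\sim0$, then $\Supp B_F$ has bounded degree too.
We use two standard facts about a bounded family of projective varieties $F$ with closed subsets $Z$:
\begin{enumerate}
\item[(B1)] The spaces $F_{\reg}\setminus Z$ have finitely many homeomorphism types~\cite[Corollaire 5.1]{Ver76}.
\item[(B2)] Boundedness is preserved by taking singular loci, irreducible components, normalizations, and normal finite covers of bounded degree that are \'etale over $F_{\reg}\setminus Z$.
\end{enumerate}
Both are proved by stratifying the parameter space.
For covers, one also uses that $\pi_1(F_{\reg}\setminus Z)$ has finitely many subgroups of each index.

\subsection{Topology of the general fibers}\label{subsec:top}
In this subsection, we prove three lemmas that will be applied to the fibers of a Mori fiber space.

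\begin{lemma}\label{lem:h2}
Let $X$ be of Fano type and $U:=X_{\reg}$.
Then, $H^2(U,\qq)$ is spanned by classes of divisors, and $\Br(U)\cong H^3(U,\zz)_{\tor}$.
\end{lemma}

\begin{proof}
Let $\tilde X\to X$ be a resolution which is an isomorphism over $U$ and such that $E:=\tilde X\setminus U$ is a simple normal crossing divisor.
By~\cite{Del71}, we have $F^2H^2(U,\cc)=H^0(\tilde X,\Omega^2(\log E))$.
A $2$-form on $U$ extends without poles to $\tilde X$ by~\cite[Theorem 1.4]{GKKP11}.
It vanishes because $\tilde X$ is rationally connected~\cite{Zha06}.
The Hodge numbers $h^{p,q}$ of $H^2(U)$ are symmetric and vanish for $p+q<2$, so only $h^{1,1}$ can be non-zero.
Hence, $H^2(U,\qq)$ has weight two and is the image of $H^2(\tilde X,\qq)$, which is spanned by divisors.
The second claim follows from~\eqref{eq:kummer}.
\end{proof}

\begin{lemma}\label{lem:generic}
There is a positive integer $c$, depending only on $d$ and $N$, with the following property.
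Let $K$ be a finitely generated extension of $\cc$.
Let $F$ be a variety over $K$ such that $F_{\bar K}$ is a $\frac1N$-lc Fano variety of dimension $d$.
Then, $c\Br(F_{\reg})$ is contained in the image of $\Br(K)$.
\end{lemma}

\begin{proof}
Set $\bar U:=(F_{\bar K})_{\reg}$.
The field $\bar K$ is abstractly isomorphic to $\cc$, so we may regard $\bar U$ as a complex variety.
By (B1) and Lemma~\ref{lem:h2}, the order of $\Br(\bar U)$ is bounded.
The units on $\bar U$ are constant, and $\Pic(\bar U)$ is finitely generated.
The Kummer sequence gives $\Pic(\bar U)[m]\cong H^1(\bar U,\zz/m)$ and $\Pic(\bar U)/m\subset H^2(\bar U,\zz/m)$ for all $m$.
Hence, the rank of $\Pic(\bar U)$ and the order of its torsion subgroup are bounded.
By Minkowski's theorem, the Galois group of $K$ acts on $\Pic(\bar U)/\tor$ through a group of bounded order.
It follows that $H^1(K,\Pic(\bar U))$ has bounded exponent.
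We conclude by the Hochschild--Serre exact sequence
\[
\Br(K)\to\ker\bigl(\Br(F_{\reg})\to\Br(\bar U)\bigr)\to H^1(K,\Pic(\bar U)).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:b1}
Let $(G,B_G)$ be a Calabi--Yau pair.
The first Betti number of $U:=G_{\reg}\setminus\lfloor B_G\rfloor$ is at most $2\dim G$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the space of logarithmic $1$-forms on a simple normal crossing compactification of $U$.
By~\cite{Del71}, we have $b_1(U)\leq2\dim\Lambda$.
Let $(G',B')$ be a $\qq$-factorial dlt modification.
The elements of $\Lambda$ are sections of $\Omega^{[1]}_{G'}(\log\lfloor B'\rfloor)$.
Let $\mathcal E$ be the subsheaf that they generate.

The orbifold cotangent sheaf of a log canonical pair with pseudo-effective log canonical divisor is generically semi-positive~\cite[Theorem 2.1]{CP15}.
For $(G',B')$, it has degree zero and contains the pull-back of $\mathcal E$.
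Thus, $\deg\mathcal E|_C\leq0$ on a general complete intersection curve $C$ of large degree.
Since $\mathcal E|_C$ is globally generated, it is trivial.
The restriction $\Lambda\to H^0(C,\mathcal E|_C)$ is injective, so $\dim\Lambda\leq\operatorname{rank}\mathcal E\leq\dim G$.
\end{proof}

\section{Mori fiber spaces of Calabi--Yau pairs}\label{sec:fib}

In this section, we prepare the geometric part of the induction.
In Subsection~\ref{subsec:mfs}, we construct a Mori fiber space and a complement on its base.
In Subsection~\ref{subsec:fibers}, we study its fibers in codimension one.

Let $(Y,B)$ be a log canonical pair, let $f\colon Y\to S$ be a contraction, and let $D\subset S$ be a prime divisor.
We denote by $t_D$ the largest $t$ such that $(Y,B+tf^*D)$ is log canonical over the generic point of $D$.
Note that $t_D>0$ if and only if $D$ is not the image of a log canonical center.

\subsection{Construction of the fibration}\label{subsec:mfs}
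In this subsection, we show that an $N$-pair can be fibered over an $N$-pair of smaller dimension without adding divisors to the complement of its reduced boundary.

\begin{proposition}\label{prop:mfs}
Let $(X,B_X)$ be an $N$-pair of positive dimension.
There exist $N$-pairs $(Y,B)$ and $(S,\Gamma)$, and a Mori fiber space $f\colon Y\to S$ of relative dimension $d\geq1$, such that:
\begin{enumerate}
\item $(Y,B)$ is crepant birational to $(X,B_X)$, and every prime divisor of $Y$ that is not a component of $\lfloor B\rfloor$ is a divisor on $X$,
\item the general fiber of $f$ is a $\frac1N$-lc Fano variety,
\item at most $d+1$ components of $\lfloor B\rfloor$ dominate $S$, and
\item if $D\subset S$ is a prime divisor and $e$ is a positive integer with $et_D\leq1$, then $\coeff_D(\Gamma)\geq1-1/e$.
\end{enumerate}
In particular, if $D$ is not a component of $\lfloor\Gamma\rfloor$, then $t_D>0$, and $et_D\leq1$ implies $e\leq N$.
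\end{proposition}

\begin{proof}
Let $(X_1,B_1)$ be a $\qq$-factorial dlt modification of $(X,B_X)$.
Only log canonical places are extracted, so $X_1$ is of Fano type~\cite[2.13]{Bir19}.
The positive log discrepancies of $(X_1,B_1)$ are at least $\frac1N$, and $X_1$ is smooth at the generic point of each log canonical center.
Hence, $X_1$ is $\frac1N$-lc.
As $-K_{X_1}$ is big, a $K_{X_1}$-minimal model program ends with a Mori fiber space $f\colon Y\to S$.
The variety $Y$ is $\qq$-factorial, $\frac1N$-lc, and of Fano type.
Let $B$ be the push-forward of $B_1$.
Then (1) and (2) hold.

Let $F$ be a general fiber.
Since $\rho(Y/S)=1$, each horizontal component of $\lfloor B\rfloor$ restricts to a divisor on $F$ that is $\qq$-linearly equivalent to a positive multiple of $-K_F$.
Consider the cone over $(F,B|_F)$ with respect to a very ample multiple of $-K_F$.
It is log canonical of dimension $d+1$.
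The horizontal components give reduced $\qq$-Cartier divisors through its vertex that are part of the boundary.
There are at most $d+1$ of them by~\cite[Theorem 18.22]{Kol92}.
This proves (3).

The base $S$ is $\qq$-factorial and of Fano type~\cite[Lemma 2.12]{Bir19}.
By the canonical bundle formula~\cite{FG14}, there is a generalized log canonical pair $(S,B_S+M_S)$ with $K_S+B_S+M_S\sim_\qq0$ and $B_S=\sum_D(1-t_D)D$.
Let $\Gamma$ be given by Lemma~\ref{lem:compl}.
The inequality $et_D\leq1$ says that $1-1/e\leq\coeff_D(B_S)$, so (4) holds.
The last assertion follows because $N\Gamma$ is integral.
\end{proof}

\subsection{Fibers over points of codimension one}\label{subsec:fibers}
In this subsection, we prove Theorem~\ref{intro:fibers}.
Here, $N$ may be any positive integer.
We compare $Y$ with the pull-back of a toroidal family that depends only on $d$ and $N$.

\begin{proof}[Proof of Theorem~\ref{intro:fibers}]
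Set $K:=\cc(S)$.
Let $F$ be the generic fiber of $f$ and $\Theta:=\Supp(B|_F)$.

\medskip
\noindent\textbf{Step 1.} We construct finitely many coordinate systems.

A fixed multiple of $-K_F$ embeds $F$ and $\Theta$, over $K$, in a fixed projective space with bounded degrees.
The corresponding Hilbert schemes give a projective family $\mathcal F\to T$ over a $\cc$-scheme of finite type and a closed subset $\mathcal Z\subset\mathcal F$.
These data depend only on $d$ and $N$, and $(F,\Theta)$ is the pull-back of $(\mathcal F,\mathcal Z)$ along a morphism $\Spec K\to T$.
We may stratify $T$ and treat the strata separately.
Thus, we assume that $T$ is a variety and that the family is flat with geometrically integral fibers.
By Noetherian induction, we are also free to shrink $T$.

We apply weak toroidalization~\cite[Theorem 1.1]{ADK13} to a projective compactification of $\mathcal F\to T$.
We obtain a proper toroidal, hence log smooth, morphism
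\[
\pi\colon(W,\partial W)\to(\overline T,\partial\overline T)
\]
between smooth complete varieties with simple normal crossing boundaries.
After shrinking $T$, we have $T\subset\overline T\setminus\partial\overline T$.
Furthermore, for every $t\in T$, the fiber $W_t$ is smooth and geometrically irreducible, and $W_t\setminus\partial W$ is a dense open subset of $\mathcal F_t\setminus\mathcal Z$.

The sheaf of relative logarithmic $1$-forms of $\pi$ is locally free of rank $d$.
Hence, $W$ is covered by finitely many open sets $W_j$, each with units $g_{j1},\dots,g_{jd}$ on $W_j\setminus\partial W$, such that
\[
\theta_j:=\frac{dg_{j1}}{g_{j1}}\wedge\dots\wedge\frac{dg_{jd}}{g_{jd}}
\]
generates the determinant of this sheaf on $W_j$.
The morphisms
\[
(g_{j1},\dots,g_{jd},\pi)\colon W_j\setminus\partial W\to\gm^d\times\overline T
\]
are \'etale and of finite type.
Let $c$ bound the cardinality of their geometric fibers, for all $j$ and all strata.
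This number depends only on $d$ and $N$.

\medskip
\noindent\textbf{Step 2.} We show that $P$ is a log canonical place of a toroidal model.

We shrink $S$ around the generic point of $D$.
We may assume that $S$ and $D$ are smooth, that $\omega_S(D)$ has a generator $\sigma$, and that $(Y,B+t_Df^*D)$ is log canonical.
We may also assume that $\Spec K\to T$ extends to a morphism $S\to\overline T$ which maps $S\setminus D$ to $T$.
Thus, $(S,D)\to(\overline T,\partial\overline T)$ is a morphism of log schemes.

Let $W_S$ be the base change of $W$ in the category of fine saturated log schemes.
It is proper over $S$, and it agrees with the usual base change over $S\setminus D$.
It is log smooth over $(S,D)$, hence toroidal~\cite{Kat89,Kat94}.
In particular, $W_S$ is a normal variety birational to $Y$ over $S$.
Its toroidal boundary $\Sigma$ is the union of the pre-images of $D$ and $\partial W$.
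The pair $(W_S,\Sigma)$ is log canonical, and $\omega_{W_S}(\Sigma)$ is an invertible sheaf, generated by $\theta_j\wedge\sigma$ on the pre-image of $W_j$.

Since $K_Y+B+t_Df^*D$ is $\qq$-linearly trivial over $S$, it has a crepant transform $K_{W_S}+B_W$.
The coefficients of $B_W$ are at most one.
Its horizontal components lie in $\Sigma$, because the generic fiber of $W_S\setminus\Sigma$ is contained in $F\setminus\Theta$.
After shrinking $S$ again, its vertical components lie over $D$.
Therefore, $B_W\leq\Sigma$, and the log discrepancies satisfy
\[
0\leq a_P(W_S,\Sigma)\leq a_P(W_S,B_W)=a_P(Y,B+t_Df^*D)\leq1-t_D<1.
\]
The number $a_P(W_S,\Sigma)$ is an integer, so it is zero.

\medskip
\noindent\textbf{Step 3.} We bound the field of constants of $P$.

Choose $j$ such that the center of $P$ on $W_S$ meets the pre-image of $W_j$.
By Step~2, the form $\omega:=\theta_j\wedge\sigma$ has a simple pole along $P$.
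Set $L:=K(g_{j1},\dots,g_{jd})$.
By Step~1, we have $[\cc(Y):L]\leq c$.
We regard $L$ as the function field of $Z:=S\times(\pp^1)^d$.
Let $\Sigma_Z$ be the sum of the pull-backs of $D$ and of the toric boundary of $(\pp^1)^d$.
Then $(Z,\Sigma_Z)$ has simple normal crossings, and $\omega$ generates $\omega_Z(\Sigma_Z)$.

The restriction of $\ord_P$ to $L$ equals $e\ord_{P_0}$ for a prime divisor $P_0$ over $Z$ and a positive integer $e$.
By the ramification formula,
\[
0=\ord_P(\omega)+1=e\,(\ord_{P_0}(\omega)+1).
\]
Hence, $P_0$ is a log canonical place of $(Z,\Sigma_Z)$ whose center maps onto $D$.
Such a divisor is a monomial valuation along a stratum of the form $D\times(\pp^1)^k$.
Thus, $\cc(P_0)$ is purely transcendental over $\cc(D)$.
It is therefore linearly disjoint from the algebraic closure $\kappa$ of $\cc(D)$ in $\cc(P)$.
We conclude that
\[
[\kappa:\cc(D)]\leq[\cc(P):\cc(P_0)]\leq[\cc(Y):L]\leq c.\qedhere
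\]
\end{proof}

\section{Boundedness of unramified classes}\label{sec:bound}

In this section, we bound the groups $H^q_{\nr}$.
We fix $n$ and the integer $N$ of Lemma~\ref{lem:compl}.
In Subsection~\ref{subsec:one}, we treat the groups in which the residues of Brauer classes take their values.
In Subsection~\ref{subsec:two}, we treat the Brauer groups themselves.

\subsection{Classes of degree one}\label{subsec:one}
In this subsection, we bound $H^1_{\nr}$ for the horizontal components of a complement.
These components need not be of Fano type.
The induction closes because their Stein factorizations are crepant covers of the base.

\begin{proposition}\label{prop:one}
For every $\delta$, there is a positive integer $c=c(n,\delta)$ such that the following statements hold for each $N$-pair $(X,B_X)$ of dimension $m$:
\begin{enumerate}
\item If $(X',B')$ is a crepant cover of $(X,B_X)$ of degree at most $\delta$, then $H^1_{\nr}(X',B')$ is of type $(c,2m)$.
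\item Assume $m\geq1$, and let $f\colon(Y,B)\to S$ be as in Proposition~\ref{prop:mfs}.
Let $V$ be the normalization of a horizontal component of $\lfloor B\rfloor$, and let $B_V$ be the different.
Then, $H^1_{\nr}(V,B_V)$ is of type $(c,2(m-1))$.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction on $m$, for all $\delta$ at once.
The case $m=0$ is trivial.
Assume $m\geq1$, and let $f\colon(Y,B)\to(S,\Gamma)$ be given by Proposition~\ref{prop:mfs}.

In case (1), let $V$ be the normalization of $Y$ in $\cc(X')$, and let $K_V+B_V$ be the pull-back of $K_Y+B$.
A prime divisor of $V$ over $\lfloor B\rfloor$ has coefficient one.
By Proposition~\ref{prop:mfs}(1), any other prime divisor of $V$ is a divisor on $X'$, with the same coefficient.
Hence, $V\to Y$ is a crepant cover and $H^1_{\nr}(X',B')\subset H^1_{\nr}(V,B_V)$.

In both cases, we now have a Calabi--Yau pair $(V,B_V)$ with a surjective morphism $g\colon V\to S$.
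We must show that $H^1_{\nr}(V,B_V)$ is of type $(c,2\dim V)$.
Let $V\to S'\to S$ be the Stein factorization of $g$.

\medskip
\noindent\textbf{Step 1.} We bound the classes on the general fiber.

Let $(G,B_G)$ be a general fiber of $V\to S'$, and let $(F,B_F)$ be the corresponding fiber of $f$.
In case (1), $G\to F$ has degree at most $\delta$ and is \'etale over $F_{\reg}\setminus\Supp B_F$.
In case (2), $G$ is the normalization of a component of $\lfloor B_F\rfloor$, and $\Supp B_G$ lies over $\Sing F\cup\Sing(\Supp B_F)$.
By (B1) and (B2), there are finitely many possibilities for the group $H_1(G_{\reg}\setminus\lfloor B_G\rfloor,\zz)$.
Its rank is at most $2\dim G$ by Lemma~\ref{lem:b1}.
Thus, $H^1_{\nr}(G,B_G)$ is of type $(c_1,2\dim G)$ for a bounded $c_1$.

\medskip
\noindent\textbf{Step 2.} We bound the classes on the base.

The degree of $S'\to S$ is bounded: it is at most $\delta$ in case (1), and at most the number of components of $B_F$ in case (2).
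Let $D'\subset S'$ be a prime divisor with image $D\subset S$ and ramification index $e'$.
Choose a prime divisor $Q\subset V$ dominating $D'$, and let $e$ be its multiplicity in the pull-back of $D'$.
The pair $(V,B_V+t_Dg^*D)$ is log canonical over the generic point of $D$.
This follows from~\cite[Proposition 5.20]{KM98} in case (1), and from adjunction in case (2).
Therefore,
\begin{equation}\label{eq:mult}
\coeff_Q(B_V)+ee't_D\leq1.
\end{equation}
In particular, $e't_D\leq1$, so $\coeff_D(\Gamma)\geq1-1/e'$.
Hence, $S'\to S$ is a crepant cover $(S',\Gamma')$ of $(S,\Gamma)$.
By induction, $H^1_{\nr}(S',\Gamma')$ is of type $(c_2,2\dim S)$ for a bounded $c_2$.

If $D'$ is not a component of $\lfloor\Gamma'\rfloor$, then $D$ is not a component of $\lfloor\Gamma\rfloor$.
In this case, \eqref{eq:mult} and the last assertion of Proposition~\ref{prop:mfs} show that $e\leq N$ and that $Q$ is not a component of $\lfloor B_V\rfloor$.

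\medskip
\noindent\textbf{Step 3.} We combine the two bounds.

Over a dense open subset of $S'$, the map $V_{\reg}\setminus\lfloor B_V\rfloor\to S'$ is a topological fiber bundle with connected fiber $G_{\reg}\setminus\lfloor B_G\rfloor$.
Let $\chi$ be in the kernel of the restriction
\[
H^1_{\nr}(V,B_V)\to H^1_{\nr}(G,B_G).
\]
By the homotopy exact sequence, $\chi$ is the pull-back of a class $\chi'\in H^1(\cc(S'))$.
Let $D'$ be a prime divisor that is not a component of $\lfloor\Gamma'\rfloor$, and let $Q$ be as in Step~2.
By~\eqref{eq:res}, we have $e\,\partial_{D'}(\chi')=\partial_Q(\chi)=0$ with $e\leq N$.
Thus, $N!\,\chi'\in H^1_{\nr}(S',\Gamma')$.
By Lemma~\ref{lem:type}, the kernel is of type $(N!\,c_2,2\dim S)$, and $H^1_{\nr}(V,B_V)$ is of type $(N!\,c_1c_2,2\dim V)$.
\end{proof}

\subsection{Classes of degree two}\label{subsec:two}
In this subsection, we prove the main theorem for $N$-pairs.
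We first check that residues are compatible with adjunction.
No smoothness of the ambient variety is needed.

\begin{lemma}\label{lem:adj}
Let $(Y,B)$ be a log canonical pair and let $H$ be a component of $\lfloor B\rfloor$.
Let $V$ be the normalization of $H$ and let $B_V$ be the different.
Then, $\partial_H$ maps $H^2_{\nr}(Y,B)$ to $H^1_{\nr}(V,B_V)$.
\end{lemma}

\begin{proof}
Let $\alpha\in H^2_{\nr}(Y,B)$, and let $Q\subset V$ be a prime divisor with $\coeff_Q(B_V)<1$.
Let $z\in Y$ be the generic point of its image.
It has codimension two.
At $z$, the divisor $\lfloor B\rfloor$ is either regular or has a node~\cite[Theorem 2.31]{Kol13}.
At a node, the different has coefficient one on each branch.
Hence, $\lfloor B\rfloor$ is regular at $z$.
It follows that $H$ is regular at $z$, and that $\alpha$ has zero residue along every other prime divisor through $z$.
The component at $z$ of the complex~\eqref{eq:kato} now reads $\partial_Q(\partial_H(\alpha))=0$.
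\end{proof}

\begin{theorem}\label{thm:main}
There is a positive integer $c$, depending only on $n$, such that $H^2_{\nr}(X,B_X)$ is of type $(c,2m^2)$ for every $N$-pair $(X,B_X)$ of dimension $m$.
\end{theorem}

\begin{proof}
We argue by induction on $m$, the case $m=0$ being trivial.
Let $f\colon(Y,B)\to(S,\Gamma)$ be given by Proposition~\ref{prop:mfs}.
Write $s:=\dim S$, so that $m=d+s$.
By Proposition~\ref{prop:mfs}(1), we have $H^2_{\nr}(X,B_X)\subset H^2_{\nr}(Y,B)$.
Hence, it suffices to bound the latter group.

Let $(V_1,B_{V_1}),\dots,(V_k,B_{V_k})$ be the pairs obtained by adjunction to the horizontal components of $\lfloor B\rfloor$.
Recall that $k\leq d+1$.
By Lemma~\ref{lem:adj}, the residues define a homomorphism
\[
\partial\colon H^2_{\nr}(Y,B)\to\bigoplus_{i=1}^kH^1_{\nr}(V_i,B_{V_i}).
\]
By Proposition~\ref{prop:one}(2), the target is of type $(c_1,2(m-1)(d+1))$ for a bounded $c_1$.

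Let $\alpha\in\ker\partial$.
Its residue vanishes along every horizontal prime divisor of $Y$.
By purity, $\alpha\in\Br(F_{\reg})$, where $F$ is the generic fiber of $f$.
By Lemma~\ref{lem:generic}, we can write $c_2\alpha=f^*\beta$ with $\beta\in\Br(\cc(S))$, for a bounded $c_2$ independent of $\alpha$.

Let $D\subset S$ be a prime divisor that is not a component of $\lfloor\Gamma\rfloor$.
Choose a prime divisor $P\subset Y$ with $f(P)=D$, and let $e$ be its multiplicity in $f^*D$.
We have $t_D>0$ and $\coeff_P(B)+et_D\leq1$.
Thus, $e\leq N$ and $P$ is not a component of $\lfloor B\rfloor$.
By~\eqref{eq:res},
\[
e\cdot\partial_D(\beta)|_{\cc(P)}=\partial_P(c_2\alpha)=0.
\]
This means that the cyclic extension of $\cc(D)$ defined by the character $e\,\partial_D(\beta)$ embeds in $\cc(P)$.
By Theorem~\ref{intro:fibers}, its degree is at most $c(d,N)$.
Hence, $\partial_D(\beta)$ is annihilated by $c_3:=N!\,c(d,N)!$.
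This number does not depend on $D$, so $c_3\beta\in H^2_{\nr}(S,\Gamma)$.
We have shown that
\[
c_2c_3\ker\partial\subset f^*H^2_{\nr}(S,\Gamma).
\]
By induction and Lemma~\ref{lem:type}, the group $\ker\partial$ is of type $(c_4,2s^2)$ for a bounded $c_4$.
Finally, since $d\geq1$, we have
\[
(m-1)(d+1)=dm+s-1\leq dm+ds=m^2-s^2.
\]
Thus, $H^2_{\nr}(Y,B)$ is of type $(c_1c_4,2m^2)$ by Lemma~\ref{lem:type}(2).
\end{proof}

\section{Examples and proofs of the theorems}\label{sec:ex}

In Subsection~\ref{subsec:examples}, we test our statements against quotient singularities and hypersurface singularities.
In Subsection~\ref{subsec:proofs}, we deduce the remaining theorems of the introduction from Theorem~\ref{thm:main}.

\subsection{Sharpness of the statements}\label{subsec:examples}
In this subsection, we give the examples announced in the introduction.
The computations are classical, see~\cite{Mil68,BG08}.

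\begin{example}
The number of generators grows quadratically.
The toric boundary $B$ of $\pp^n$ satisfies $\Br(\pp^n,B)=\Br(\gm^n)\cong(\qq/\zz)^{\binom n2}$.
For an example without boundary, let $G\cong(\zz/m)^{n-1}$ be the group of diagonal matrices in $\mathrm{SL}_n(\cc)$ of order dividing $m$, and set $X:=\mathbb A^n/G$.
The universal cover of $X_{\reg}$ is the complement of a closed subset of codimension at least two in $\mathbb A^n$, so it is $2$-connected.
Hence,
\[
H_2(X_{\reg},\zz)\cong H_2(G,\zz)\cong(\zz/m)^{\binom{n-1}2}.
\]
\end{example}

For the next examples, let $h$ be a weighted homogeneous polynomial of degree $a$ in $k\geq3$ variables, with positive integral weights and an isolated singularity.
Let $\tau$ be the monodromy on its Milnor lattice, and let $b$ be the multiplicity of the eigenvalue one.
Let $m\geq2$ be prime to $a$.
The link $M$ of $\{h+w^m=0\}$ is $(k-2)$-connected, and the Thom--Sebastiani theorem gives
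\begin{equation}\label{eq:link}
\pi_{k-1}(M)\cong H_{k-1}(M,\zz)\cong\operatorname{coker}(1+\tau+\dots+\tau^{m-1})\cong(\zz/m)^b.
\end{equation}
Indeed, since $\tau^a=1$, this operator has determinant $m^b$.
At a prime dividing $m$, the $\tau$-invariant sublattice is an equivariant direct summand, on which the operator is multiplication by $m$.
The hypersurface is a klt quasi-cone if the sum of the weights of $h$ is larger than $a(1-1/m)$.
This holds in all the cases below.

\begin{example}
Both summands in Theorem~\ref{intro:pi2} are needed.
For $h=x^3+y^3+z^3$ and $m$ prime to $3$, formula~\eqref{eq:link} gives $\pi_2(M)\cong(\zz/m)^2$.
So the exponent is unbounded in dimension three.
The polynomial $h=x^2z+y^{2g+1}+z^{2g+1}$ defines a curve of genus $g$ in $\pp(g,1,1)$.
For $m=2$, we obtain $\pi_2(M)\cong(\zz/2)^{2g}$.
So the number of generators is unbounded as well.
\end{example}

\begin{example}
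The Jordan property fails for $\pi_3$.
Let $h=xy+z_1^a+z_2^a$ with $a\geq2$, so that $b=a-1$.
For $m$ prime to $a$, the hypersurface
\[
\{xy+z_1^a+z_2^a+w^m=0\}\subset\mathbb A^5
\]
is a four-dimensional klt quasi-cone with an isolated singularity.
Its link is $2$-connected and has $\pi_3(M)\cong(\zz/m)^{a-1}$.
No pair $(c,r)$ is a type for all of these groups.
\end{example}

\subsection{Proof of the theorems}\label{subsec:proofs}
In this subsection, we prove Theorems~\ref{intro:brauer}--\ref{intro:cy}.
Theorem~\ref{intro:fibers} was proved in Subsection~\ref{subsec:fibers}.
We set $c(n):=N!\,c$, where $c$ is given by Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{intro:cy}]
A small $\qq$-factorialization does not change $\Br(X,B)$, so we may assume that $X$ is $\qq$-factorial.
By Lemma~\ref{lem:compl}, there is an $N$-pair $(X,\Gamma)$ with $\Gamma\geq\sum_P(1-1/m_P)P$.
If $P$ is not a component of $\lfloor\Gamma\rfloor$, then $m_P\leq N$.
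Hence, $N!\Br(X,B)\subset H^2_{\nr}(X,\Gamma)$.
We conclude by Theorem~\ref{thm:main} and Lemma~\ref{lem:type}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:brauer}]
Choose a klt Calabi--Yau pair $(X,B)$.
The group $\Br(X_{\reg})$ is contained in $\Br(X,B)$, and it is finite by Lemma~\ref{lem:h2}.
We apply Theorem~\ref{intro:cy} and Lemma~\ref{lem:type}(4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:pi2}]
We first show that $\Br(X_{\reg})$ is of type $(c(n),2n^2)$.
For a variety of Fano type, this was just proved.
Let $X=\Spec R$ be a klt quasi-cone with invariant boundary $\Delta$.
We may assume that $\gm$ acts faithfully.
Consider the projective cone $\overline X:=\operatorname{Proj}R[t]$ with $\deg t=1$, and the ample divisor $H:=\{t=0\}$.
Then $X=\overline X\setminus H$.
The variety $\overline X$ is the quotient of the complement of the vertex in $X\times\mathbb A^1$ by a $\gm$-action that has finite stabilizers and is free in codimension one.
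Hence, $(\overline X,\overline\Delta+H)$ is plt.
Moreover, $K_{\overline X}+\overline\Delta+H\sim_\qq-aH$, where $a>0$ is the log discrepancy of the valuation defined by the grading.
Thus, $\overline X$ is of Fano type, and it carries a Calabi--Yau pair $(\overline X,B)$ with $\lfloor B\rfloor=H$.
Since $\Br(X_{\reg})\subset\Br(\overline X,B)$, the claim follows from Theorem~\ref{intro:cy}.

By~\eqref{eq:kummer}, the finite group $H_2(X_{\reg},\zz)_{\tor}$ is isomorphic to a quotient of $\Br(X_{\reg})$.
Lemma~\ref{lem:type} gives the statement about homology.

The group $\pi_1(X_{\reg})$ is finite by~\cite{Bra21}.
Let $\tilde X\to X$ be the quasi-\'etale cover that extends the universal cover of $X_{\reg}$.
If $X$ is of Fano type, then so is $\tilde X$.
If $X$ is a klt quasi-cone, then so is $\tilde X$, since the action lifts after an isogeny of $\gm$.
Removing a closed subset of complex codimension at least two from a smooth variety changes neither $\pi_1$ nor $\pi_2$.
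By the Hurewicz theorem,
\[
\pi_2(X_{\reg})\cong\pi_2(\tilde X_{\reg})\cong H_2(\tilde X_{\reg},\zz).
\]
The statement about homology, applied to $\tilde X$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:scfc}]
Let $X$ be the given variety, and let $\tilde X$ be as in the previous proof.
The scfc cover $Y$ is the spectrum of the Cox ring of $\tilde X$, see~\cite[Section 5]{BM24}.
The group $\Cl(\tilde X)$ is free, so it is the character group of a torus $\mathbb T$.
Outside a closed subset of codimension at least two, $Y$ is a principal $\mathbb T$-bundle over $\tilde X_{\reg}$~\cite[Section 1.6]{ADHL15}.
By the homotopy exact sequence, $\pi_2(Y_{\reg})$ is the kernel of the map
\[
H_2(\tilde X_{\reg},\zz)\to\pi_1(\mathbb T)=\Hom(\Cl(\tilde X),\zz)
\]
given by pairing with first Chern classes.
By Lemma~\ref{lem:h2}, this kernel is the torsion subgroup.
The result follows from Theorem~\ref{intro:pi2}.
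\end{proof}

\end{document}
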